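\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dirr}{\delta_{\mathrm{irr}}}
\newcommand{\dsep}{\delta_{\mathrm{sep}}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Domination of $M_{g,n}$ by products of curves}
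\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space $M_g$ is not dominated by a product of curves when $g\geq 31$, and that only finitely many of the spaces $M_{g,n}$ with $g\geq 1$ are dominated by such a product. For $g=1$, $3$ and $4$, we determine exactly which ones are. The proof in low genus rests on an arithmetic obstruction: a smooth proper Deligne--Mumford stack over $\zz$ whose complex fiber is dominated by a product of curves has no nonzero holomorphic forms of positive degree.
\end{abstract}

\maketitle

\section{Introduction}

Severi expected that a general curve of any genus could be written down in terms of free parameters, that is, that $M_g$ is unirational. This is true for $g\leq 14$; see \cite{Farkas}. It fails for $g\geq 24$, where Harris, Mumford and Eisenbud showed that $M_g$ is of general type \cite{HM,EH}.

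There is a more generous notion of parametrization, in which the parameters remain independent but each one ranges over an arbitrary curve. A variety is \emph{dominated by a product of curves} if it receives a dominant rational map from some $C_1\times\cdots\times C_m$. Grothendieck hoped that every variety has this property, and Serre found a counterexample in 1964 \cite{GS}. The Kodaira dimension is no obstruction, since products of curves are typically of general type. To our knowledge, Grothendieck's question had not been decided for any $M_g$ of general type. We answer it for all but finitely many moduli spaces of pointed curves.

\begin{thm}\label{main}
If $g\geq 31$, then $M_g$ is not dominated by a product of curves. Moreover, there are only finitely many pairs $(g,n)$ with $g\geq 1$ for which $M_{g,n}$ is dominated by a product of curves.
\end{thm}

The first assertion is a special case of a rigidity statement for products of arbitrary varieties.

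\begin{thm}\label{slices}
Assume $g\geq 31$. Let $f\colon W\times Y\dashrightarrow M_g$ be a dominant rational map that does not factor through the projection to $Y$. Then, for general $w\in W$, the image of $\{w\}\times Y$ has codimension greater than $(g-1)/30$. In particular,
\[
\dim W>\frac{g-1}{30}.
\]
\end{thm}

\noindent It follows that a product of positive-dimensional varieties with a dominant, generically finite map to $M_g$ has fewer than $90$ factors, whatever the genus $g\geq 31$.

When $W$ is a curve, one may think of $f$ as a deformation of a family of curves over the fixed base $W$. Arakelov proved that a non-isotrivial family is rigid if the positions of its singular fibers are also fixed \cite{Arakelov}. In Theorem~\ref{slices} the singular fibers are free to move, and they need not be semistable.

Next, we turn to low genus, where we use the fact that $\Mb_{g,n}$ has good reduction at every prime. Fontaine and Abrashkin showed that a smooth proper scheme over $\zz$ has no nonzero holomorphic $i$-forms for $1\leq i\leq 3$ \cite{Fontaine,Abrashkin}. Domination by a product of curves forces the same conclusion in every degree.

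\begin{thm}\label{arith}
Let $\X$ be a smooth proper Deligne--Mumford stack over $\zz$ such that the coarse space of $\X_\cc$ is a projective variety. If this variety is dominated by a product of curves, then $H^0(\X_\cc,\Omega^i)=0$ for all $i>0$.
\end{thm}

As an application, we obtain the complete answer in three genera.

\begin{cor}\label{low}
For $g=1$, $3$ and $4$, the space $M_{g,n}$ is dominated by a product of curves if and only if $n\leq 10$, $n\leq 14$ and $n\leq 15$, respectively. The space $M_{2,n}$ is dominated by a product of curves for $n\leq 12$, and is not for $n\geq 14$.
\end{cor}

\begin{rem}
The finitely many cases that we leave undecided include $M_{2,13}$ and $M_g$ for $15\leq g\leq 30$. We also do not know whether $M_g$ can be dominated, for large $g$, by a product of two varieties of smaller dimension.
\end{rem}

The classical obstructions are of two kinds. Serre's example is a surface in an abelian variety, and his argument uses the group law. Deligne \cite[Section~7]{DeligneK3} and Schoen \cite{Schoen} use restrictions on Hodge structures, which are typically checked through the monodromy of a family. The space $\Mb_g$ is simply connected \cite{BP} and rigid \cite{Hacking}, so neither an Albanese map nor such a family is available.

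Two other lines of work are close to ours. Sernesi studied deformations of fibrations over $\mathbb{P}^1$ that contain a general curve \cite{Sernesi}; this is the case $W=\mathbb{P}^1$ of the situation in Theorem~\ref{slices}. The recent preprint \cite{Cov} bounds from below, linearly in $g$, the genus of any curves that cover $M_g$. This constrains the genera of the factors in a dominating product, but it does not exclude such a product.

\subsection{Methods}
Suppose that a family of curves over a fixed curve $B$ deforms in all but $r$ of the $3g-3$ directions in moduli. The wedge product of the corresponding Kodaira--Spencer classes gives a nonzero rational section of a line bundle on the $r$th fiber power of the family. Intersecting its divisor with nef classes bounds the Hodge degree of the family in terms of the poles of this section. The genus of $B$ does not enter. For $r\leq (g-1)/30$, the bound forces the family into a Brill--Noether or Petri divisor.

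The main difficulty is to control the poles at fibers that are not semistable. For this we prove an inequality for automorphisms of stable curves (Proposition~\ref{local}). It is in the spirit of the Reid--Tai analysis of Harris and Mumford \cite[Section~1]{HM}, with an additional term that measures how much of the curve is moved.

For Theorem~\ref{arith}, we use a $7$-adic form of Deligne's observation that the adjoint representation attached to a product of curves has only the Hodge weights $-1$, $0$ and $1$. This representation lies within the range of Fontaine's classification, regardless of the degree of the cohomology from which it comes.

\subsection{Structure of the paper}
Section~\ref{auts} contains the inequality for automorphisms. We use it in Section~\ref{fixedbase} to prove Theorem~\ref{slices}. Section~\ref{overZ}, which is independent of these two, contains the proof of Theorem~\ref{arith}. In Section~\ref{pointed}, we construct canonical forms on $\Mb_{g,n}$ and deduce Theorem~\ref{main} and Corollary~\ref{low}.

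\subsection{Notations and conventions}
Varieties are irreducible, and are complex unless another field is specified. We write $\Mb_{g,n}$ for the stack of stable curves and $M_{g,n}$ for the coarse space of smooth curves. Let $\pi$ be the universal curve over $\Mb_g$, with relative dualizing sheaf $\omega$, and set $\ee=\pi_*\omega$ and $\Q=\pi_*\omega^2$. The total boundary class is $\delta=\dirr+\dsep$, where $\dirr=\delta_0$ and $\dsep=\sum_{i\geq1}\delta_i$. We use the standard identities
\begin{equation}\label{mumford}
\Q=\Omega^1_{\Mb_g}(\log\delta),\qquad \det \Q=13\lambda-\delta,\qquad \kappa=12\lambda-\delta,\qquad K_{\Mb_g}=13\lambda-2\delta,
\end{equation}
where $\lambda=\det\ee$ and $\kappa=\pi_*(c_1(\omega)^2)$; see \cite{ACG,HM}.

\section{Automorphisms of a stable fiber}\label{auts}

In this section, $k$ is an algebraically closed field of characteristic zero and $g\geq 31$.

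\subsection{The inequality}\label{setup}
Let $R$ be the local ring of a smooth curve over $k$ at a closed point. Let $G$ be a cyclic group of order $N$ acting faithfully on the $k$-algebra $R$. Choose a uniformizer $s$ that is an eigenvector, and write $t^\alpha=s^{N\alpha}$ for $\alpha\in\frac1N\zz$. An eigenvector in a representation of $G$ has \emph{weight} $\alpha\in[0,1)$ if it transforms like $t^\alpha$. The \emph{age} of a representation is the sum of the weights of an eigenbasis.

Consider a stable curve of genus $g$ over $R$, with smooth generic fiber and a compatible action of $G$. Let $C$ be its closed fiber. Each node has a formal equation $uv=t^\theta$, and we call $\theta>0$ its \emph{thickness}. If $G$ preserves the node and both of its branches, then
\begin{equation}\label{thickness}
\theta\equiv\alpha+\alpha'\pmod 1,
\end{equation}
where $\alpha$ and $\alpha'$ are the weights of the cotangent lines of the two branches.

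Define the \emph{mass} of a node to be $\theta$ if it is nonseparating and $8\theta$ if it is separating, and let $\mu$ be the total mass of the nodes. Call an irreducible component $Z\subset C$ \emph{passive} if $G$ fixes it pointwise, and \emph{active} otherwise. Set
\[
A=\age H^0(C,\omega_C^2),\qquad d_Z=\deg\omega_C|_Z,\qquad D=\sum_{Z\text{ active}}d_Z.
\]

\begin{prop}\label{local}
If $C$ is singular, or if $G$ acts nontrivially on $C$, then
\[
A+\mu\geq 1+\frac{D}{60}.
\]
\end{prop}

We will divide $A+\mu$ among the active components and estimate the share of each.

\subsection{The share of one component}
Call a node a \emph{join} if it lies on two different components. We do not normalize the components, so each $Z$ is an integral nodal curve. Let $h$ be its arithmetic genus, let $S_Z$ be the set of joins on it, and let $m=\#S_Z$. Then $d=d_Z=2h-2+m$. Set
\[
L_Z=\omega_Z^2(S_Z),\qquad V_Z=H^0(Z,L_Z).
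\]
The degree of $L_Z$ is $2h-2+d$. Hence $\dim V_Z=3h-3+m$, and $V_Z$ surjects onto the restriction of $L_Z$ to any effective Cartier divisor of degree at most $d-1$. The coefficient of $(du/u)^2$ at each join gives an exact sequence of representations
\[
0\to\bigoplus_Z V_Z\to H^0(C,\omega_C^2)\to k^{\{\text{joins}\}}\to 0.
\]
Write $\ell_Z$ and $\ell_p$ for the lengths of the orbits of a component $Z$ and a join $p$. The permutation representation on an orbit of length $\ell$ has age $(\ell-1)/2$. Therefore $A=\sum_Z a_Z$, where
\begin{equation}\label{share}
a_Z=\frac1{\ell_Z}\age\Big(\bigoplus_{Z'\in G\cdot Z}V_{Z'}\Big)+\sum_{p\in S_Z}\frac{\ell_p-1}{4\ell_p}.
\end{equation}
Note that each join on $Z$ that is not fixed contributes at least $1/8$ to $a_Z$.

If $Z$ is preserved by $G$, let $e=e_Z$ be the order of the image of $G$ in $\Aut(Z)$.

\begin{lem}\label{orders}
Let $Z$ be an active component that is preserved by $G$.
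\begin{enumerate}
\item If $h=0$, then $S_Z$ contains an orbit of length $e$.
\item If $h=1$ and $G$ fixes a point of $S_Z$, then $e\leq6$. If it fixes two, then $e\leq 4$.
\item If $h\geq2$, then $e\leq 4h+2$.
\end{enumerate}
In particular, $e\leq 2d+4$ whenever $G$ fixes a point of $S_Z$.
\end{lem}

\begin{proof}
A finite cyclic group of automorphisms of $\mathbb{P}^1$ acts freely away from two points. This gives (1), since $m\geq3$. Part (2) is the usual classification for pointed curves of genus one. For (3), let $h'$ be the geometric genus. If $h'\geq2$, apply Wiman's bound $e\leq 4h'+2$ \cite{Wiman}. If $h'=1$, then either $e\leq 6$ or the group acts by translations, and hence freely on the $2h-2$ preimages of the nodes. If $h'=0$, the $2h\geq4$ preimages of the nodes contain a free orbit.
\end{proof}

We write $\langle x\rangle$ for the fractional part of $x$.

\begin{lem}\label{jets}
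Let $Z$ be an active component that is preserved by $G$, and let $p\in S_Z$ be a fixed point whose cotangent line has weight $\alpha$. Set $J=d$ if $m=2$, and $J=d-1$ otherwise. Then
\[
\age V_Z\geq\sum_{i=1}^J\langle i\alpha\rangle.
\]
The denominator of $\alpha$ is exactly $e$. In particular, $\age V_Z\geq j(j+1)/(2e)$ whenever $0\leq j\leq J$ and $j<e$.
\end{lem}

\begin{proof}
The image of $G$ in $\Aut(Z)$ acts faithfully on the cotangent line, so $\alpha$ has denominator $e$. If $u$ is an eigencoordinate at $p$, then $L_Z|_{Jp}$ has the basis $u^i(du/u)^2$ for $1\leq i\leq J$, with weights $\langle i\alpha\rangle$. It remains to see that $V_Z\to L_Z|_{Jp}$ is surjective, and this needs proof only when $S_Z=\{p,p'\}$. By duality, $H^1(L_Z(-dp))$ vanishes unless $\omega_Z(p')\cong\OO_Z((d-1)p)$. These line bundles are not isomorphic, because $p'$ is a base point of the first and not of the second.
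\end{proof}

By a \emph{tail} we mean an active component with $(h,m)=(1,1)$ that is preserved by $G$. We call a component \emph{large} if it is preserved by $G$, contains a fixed join, and has $e>40$. By Lemma~\ref{orders}, a large component has $d\geq19$.

\begin{lem}\label{crude}
If $Z$ is active and is not a tail, then $a_Z\geq d/30$. If $Z$ is large, then $a_Z\geq d/8$.
\end{lem}

\begin{proof}
First suppose $\ell_Z\geq2$. A representation induced from a character of a subgroup of index $\ell$ has age at least $(\ell-1)/2$. The first term of \eqref{share} is therefore at least $\frac14\dim V_Z$, and this is at least $d/8$ unless $(h,m)=(0,3)$. In that case, a fixed join would connect $Z$ to the only other member of its orbit. Since $g>2$, one of the three joins is not fixed, and $a_Z\geq 1/8$.

Now suppose $Z$ is preserved by $G$. If $e<d$, evaluate $V_Z$ on $q=\lfloor (d-1)/e\rfloor\geq 1$ general orbits. Since $d\leq 2qe$, we find
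\[
\age V_Z\geq \frac{q(e-1)}2\geq\frac{qe}4\geq \frac d8.
\]
We may thus assume $e\geq d$. If $h=0$, the orbit in Lemma~\ref{orders}(1) contributes at least $e/8\geq d/8$. If $h\geq1$ and some join on $Z$ is fixed, then $d\geq2$, and Lemmas~\ref{orders} and~\ref{jets} give
\[
\age V_Z\geq\frac{d(d-1)}{4d+8}.
\]
This is at least $d/16$, and it is at least $d/8$ when $d\geq4$. The claim for large components is now proved.

Finally, suppose that $h\geq 1$ and no join on $Z$ is fixed. The joins contribute at least $m/8$, so it suffices to show that $\age V_Z\geq(2h-2)/30$ when $h\geq2$. No weight occurs four times in $V_Z$. Otherwise, a nonzero eigensection would vanish on three general orbits, although $\deg L_Z\leq 2d\leq 2e$. Hence, with $v=\dim V_Z$,
\[
\age V_Z\geq\frac1e\sum_{i=0}^{v-1}\Big\lfloor \frac i3\Big\rfloor\geq\frac{v(v-3)}{6e}.
\]
Here either $m\geq2$, or $m=0$ and $h=g$. In both cases $v-3\geq h$. Since $v\geq 3h-3$ and $e\leq5h$, the age is at least $(h-1)/10$.
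\end{proof}

\subsection{Proof of Proposition~\ref{local}}
If $G$ acts trivially on $C$, then $D=0$, and every thickness is a positive integer by \eqref{thickness}. The inequality follows, so assume that some component is active.

Call a join between an active and a passive component a \emph{border join}. For each active $Z$, we form a number $b_Z$ by starting from $a_Z$ and making the following adjustments.
\begin{itemize}
\item The mass of each border join is given to its active component.
\item If a tail meets an active component that is not large, the mass of their join is given to the tail.
\item If a tail meets a large component, then $1/30$ is transferred from that component to the tail.
\end{itemize}
Two tails cannot meet, so no mass is used twice. Therefore $\sum b_Z\leq A+\mu$.

The join on a tail is fixed and separating. If the neighboring component is not large, then \eqref{thickness} shows that this join has mass at least $8/(6\cdot 40)=1/30$. A large component meets at most $d+2$ tails and has $d\geq19$, so it retains
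\begin{equation}\label{large}
b_Z\geq\frac d8-\frac{d+2}{30}\geq 1+\frac d{30}.
\end{equation}
Together with Lemma~\ref{crude}, this shows that $b_Z\geq d_Z/30$ for every active $Z$. If all components are active, then $D=2g-2\geq60$, and $A+\mu\geq D/30\geq 1+D/60$, as required.

Otherwise there is at least one border join. Set $\sigma_Z=b_Z-d_Z/60\geq0$. We must show that $\sum\sigma_Z\geq1$. We claim that
\begin{enumerate}
\item[(i)] $\sigma_Z\geq1/2$ if $Z$ contains a border join;
\item[(ii)] $\sigma_Z\geq1$ if $Z$ contains two border joins, or a separating one.
\end{enumerate}
This suffices, because if $C$ has only one border join then that join is separating.

Let $Z$ be an active component containing a border join. Then $Z$ is preserved by $G$, and its border joins are fixed. By \eqref{thickness}, the thickness of each is at least the weight of the cotangent line of $Z$ there, and so at least $1/e$. By \eqref{large} we may assume that $Z$ is not large. Thus $b_Z$ is at least $a_Z$ plus the masses of the border joins on $Z$.

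\medskip
\textit{Case 1: $e\leq d$.} Let $q=\lfloor d/e\rfloor$, so that $d<2qe$. The sum $\sum_{i=0}^{d-1}\langle i\alpha\rangle$ contains $q$ full periods, so $\age V_Z\geq q(e-1)/2$ by Lemma~\ref{jets}. Hence
\[
a_Z-\frac d{60}\geq\frac{e-1}2-\frac e{30}.
\]
For $e\geq3$, adding $1/e$ gives at least $1$. For $e=2$, the right side is positive and each border join has thickness at least $1/2$. Both claims follow.

\medskip
\textit{Case 2: $e>d$ and $h=0$.} An orbit of length $e$ in $S_Z$ contributes $(e-1)/4$ to $a_Z$, so $a_Z-d/60\geq7(e-1)/30$. Adding $1/e$ gives at least $1/2$, and adding $8/e$ gives at least $1$. If there are two border joins, they are the two fixed points of $Z$. Their weights are $\alpha$ and $1-\alpha$, so their masses add up to at least $1$.

\medskip
\textit{Case 3: $e>d$ and $h=1$.} Here $e\leq6$ and $d\leq5$. A separating border join gives $\sigma_Z\geq 8/6-5/60>1$. If there is none, then $m\geq2$, so $J\geq2$ and $\age V_Z\geq3/e$. One border join then gives $\sigma_Z\geq4/6-5/60>1/2$. If there are two, then $e\leq4$, and $\sigma_Z\geq5/4-3/60>1$.

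\medskip
\textit{Case 4: $e>d$ and $h\geq2$.} If $m\geq2$, then $J\geq2h\geq4$, and $J<e\leq2J+2$ by Lemma~\ref{orders}. Lemma~\ref{jets} gives
\[
\sigma_Z\geq\frac J4+\frac1{2J+2}-\frac{J+1}{60}\geq1.
\]
If $m=1$, then the border join is separating and $J=2h-2$, so
\[
\sigma_Z\geq\frac{(h-1)(2h-1)+8}{4h+2}-\frac{2h-1}{60}\geq1.
\]
This proves (i) and (ii), and with them the proposition. \qed

\section{Families over a fixed curve}\label{fixedbase}

In this section, we prove Theorem~\ref{slices} by comparing two inequalities for the degrees of $\lambda$, $\dirr$ and $\dsep$ on a family of curves.

\subsection{An inequality for families with many deformations}
Let $B$ be a smooth projective complex curve, let $Y$ be a variety, and let $k$ be an algebraic closure of $\cc(Y)$. Set $K=k(B_k)$. A derivation $\partial$ of $\cc(Y)$ over $\cc$ extends uniquely to $k$, and then to a derivation of $K$ that kills $\cc(B)$. \emph{This extension preserves every local ring of $B_k$.} This is the only way in which we use that $B$ does not vary with the point of $Y$.

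Let $X$ be a smooth projective curve of genus $g$ over $K$. Each $\partial$ has a Kodaira--Spencer class
\[
\xi(\partial)\in H^1(X,T_X)=H^0(X,\omega_X^2)^\vee.
\]
Choose a finite Galois cover $B'\to B_k$ over which $X$ has a stable model $\pi\colon S\to B'$. The Galois group acts on $S$, by uniqueness of stable models. In this section, $\lambda$, $\kappa$, $\dirr$ and $\dsep$ denote the degrees of these classes on $B'$, divided by the degree of $B'\to B_k$.

\begin{prop}\label{upper}
Assume $g\geq31$, and let $r=\lfloor (g-1)/30\rfloor$. Suppose that there are derivations $\partial_1,\dots,\partial_{3g-3-r}$ of $\cc(Y)$ whose Kodaira--Spencer classes are linearly independent over $K$. Then
\[
378\lambda\leq 59\,(\dirr+5\dsep).
\]
\end{prop}

\begin{proof}
Contraction with $\xi(\partial_1)\wedge\cdots\wedge\xi(\partial_{3g-3-r})$ defines a nonzero rational map of vector bundles on $B'$,
\[
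\eta\colon\det\Q\dashrightarrow\textstyle\bigwedge^r\Q\subset\Q^{\otimes r}.
\]
Let $S^r$ be the $r$th fiber power of $S$ over $B'$. It is a normal projective variety, since it is flat over $B'$ with reduced fibers and smooth connected generic fiber. Let $\omega_i$ be the pullback of $\omega_{S/B'}$ from the $i$th factor. By the K\"unneth formula, $\eta$ is a nonzero rational section of
\[
\omega_1^2\otimes\cdots\otimes\omega_r^2\otimes(\det\Q)^{-1}
\]
on $S^r$, and it is regular on the generic fiber. We first bound its poles, and then take degrees.

\medskip
\textit{Poles.} Fix $x\in B_k$ and a point of $B'$ above it, with local ring $R$ and stabilizer $G$. We are in the situation of Section~\ref{setup}, and we use its notation. The ring $O=R^G$ has uniformizer $t$, and $R=O[s]$. Since $O$ is unramified over $\OO_{B_k,x}$, the derivations $\partial_i$ preserve $O$.

Call $x$ \emph{good} if the fiber $C$ is smooth and $G$ acts trivially on it. In that case, the map from the completion of $\Spec R$ to the universal deformation of $C$ is $G$-invariant, so it is defined over the completion of $O$. The classes $\xi(\partial_i)$ are then regular, and $\eta$ has no pole over $x$.

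Suppose $x$ is not good. Reorder the derivations so that $\partial_1(t)$ has the smallest valuation among the $\partial_i(t)$. After subtracting $O$-multiples of $\partial_1$ from the others, we may assume that $\partial_i(t)=0$ for $i\geq2$. This changes $\eta$ at most by a sign. The derivations $t\partial_1,\partial_2,\partial_3,\dots$ now preserve both $R$ and the ideal $(s)$. Since $\Q$ is the logarithmic cotangent bundle of $\Mb_g$, their Kodaira--Spencer classes are $G$-equivariant linear maps $\Q_R\to R$.

Choose an $R$-basis $q_1,\dots,q_{3g-3}$ of $\Q_R$ consisting of eigenvectors, with weights $\alpha_j$. Then $\sum\alpha_j=A$. An equivariant map $\Q_R\to R$ sends $q_j$ to a multiple of $t^{\alpha_j}$. It therefore sends the invariant element $q_j'=t^{-\alpha_j}q_j$ into $R$. It follows that
\begin{equation}\label{lattice}
\eta(q_1\wedge\cdots\wedge q_{3g-3})\in t^{A-1}\textstyle\bigwedge^r\big(Rq'_1\oplus\cdots\oplus Rq'_{3g-3}\big).
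\end{equation}

We measure orders of vanishing along vertical divisors so that $t$ has order $1$. Along every component $Z$ of $C$, the rational section $q_j'$ of $\omega_{S/B'}^2$ has order at least $-\alpha_j>-1$. If $Z$ is passive, then $G$ acts trivially on the rational quadratic differentials on $Z$. Since $q_j'$ is invariant, its order along $Z$ is then an integer, and hence is nonnegative. By \eqref{lattice}, the order of $\eta$ along the component $Z_1\times\cdots\times Z_r$ of $C^r$ is at least
\begin{equation}\label{order}
A-1-\#\{i: Z_i\text{ is active}\}.
\end{equation}

\medskip
\textit{Degrees.} The classes $\omega_i$ are nef \cite{Arakelov}, so the horizontal part of the divisor of $\eta$ has nonnegative intersection with $\omega_1\cdots\omega_r$. The degree of $\omega_1\cdots\omega_r$ on $Z_1\times\cdots\times Z_r$ is $d_{Z_1}\cdots d_{Z_r}$. There are $\deg(B'/B_k)/N$ points of $B'$ over $x$, and $t$ vanishes to order $N$ at each. Intersecting the divisor of $\eta$ with $\omega_1\cdots\omega_r$ and using \eqref{order}, we obtain
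\[
2r(2g-2)^{r-1}\kappa-(2g-2)^r(13\lambda-\delta)\ \geq\sum_{x\text{ not good}}\Big((2g-2)^r(A_x-1)-r(2g-2)^{r-1}D_x\Big).
\]
Divide by $(2g-2)^r$. Since $r/(2g-2)\leq1/60$ and $\kappa\geq0$, Proposition~\ref{local} gives
\[
13\lambda-\delta\leq\frac\kappa{30}+\sum_{x\text{ not good}}\Big(1-A_x+\frac{D_x}{60}\Big)\leq\frac{\kappa}{30}+\sum_x\mu_x=\frac{\kappa}{30}+\dirr+8\dsep.
\]
Substituting $\kappa=12\lambda-\delta$ yields $378\lambda\leq59\dirr+269\dsep$, which implies the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{slices}}
The opposite inequality comes from the divisors that Harris, Mumford and Eisenbud used to compute the Kodaira dimension.

\begin{lem}\label{divisor}
For $g\geq31$, there is an effective divisor $E$ on $\Mb_g$ of class $a\lambda-\sum b_i\delta_i$ with $b_0>0$, $a\leq\frac{32}5b_0$, and $b_i\geq5b_0$ for all $i\geq1$.
\end{lem}

\begin{proof}
If $g+1$ is composite, take a Brill--Noether divisor. By \cite[Theorem~1]{EH}, its class is a positive multiple of
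\[
(g+3)\lambda-\frac{g+1}6\delta_0-\sum_{i\geq1}i(g-i)\delta_i.
\]
Thus $a/b_0=6+12/(g+1)\leq 51/8$ and $b_i/b_0\geq 6(g-1)/(g+1)>5$.

If $g+1$ is prime, then $g=2c-2$ with $c\geq19$, and we take the Petri divisor of \cite[Theorem~2]{EH}. Up to a positive multiple, it has $a=6c^2+c-6$, $b_0=c(c-1)$ and $b_1=(2c-3)(3c-2)$, with $b_i\geq b_1$ for $i\geq1$. Thus $a/b_0\leq 6+127/342<32/5$ and $b_1/b_0>5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slices}]
Let $r=\lfloor(g-1)/30\rfloor$, and suppose that the image of a general slice $\{w\}\times Y$ has codimension at most $r$. At a general point $(w,y)$, the differential of $f$ has rank at least $3g-3-r$ on $T_yY$ and is nonzero on $T_wW$. Moreover, the curve $f(w,y)$ has no nontrivial automorphisms and does not lie on the divisor $E$ of Lemma~\ref{divisor}.

Choose an irreducible curve in $W$ that is smooth at $w$, with a tangent direction that is not killed by the differential. Let $B$ be its smooth projective model. Over the locus of curves without automorphisms, $M_g$ carries a universal family. The map $B\times Y\dashrightarrow M_g$ therefore defines a curve $X$ over $K=k(B_k)$. The rank condition is open, so $X$ satisfies the hypothesis of Proposition~\ref{upper}.

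The image of $B'$ in $\Mb_g$ is not contained in $E$, so $E$ has nonnegative degree on $B'$. This gives $\dirr+5\dsep\leq\frac{32}5\lambda$. By Proposition~\ref{upper},
\[
378\lambda\leq 59\cdot\frac{32}{5}\,\lambda=\Big(378-\frac25\Big)\lambda.
\]
But $X$ is not isotrivial over $k$, so $\lambda>0$ \cite{Arakelov}. This contradiction proves the bound on the codimension. Since $f$ is dominant, that codimension is at most $\dim W$.
\end{proof}

\section{An obstruction from good reduction}\label{overZ}

In this section, we prove Theorem~\ref{arith}. We write $H^i$ for geometric \'etale cohomology with coefficients in $\qq_7$, and $G_F$ for the absolute Galois group of a number field $F$. Hodge--Tate weights are normalized so that $\qq_7(-1)$ has Hodge--Tate weight $1$.

Say that a representation of $G_\qq$ over $\qq_7$ has \emph{level one} if it is unramified away from $7$ and crystalline at $7$. This property is preserved by sums, tensor products, duals and subquotients. We use the following theorem.

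\begin{thm}[Fontaine {\cite[Th\'eor\`eme~2]{Fontaine}}]\label{fontaine}
Let $V$ be a $7$-adic representation of $G_\qq$ of level one whose Hodge--Tate weights lie in an interval of length $3$. Then every irreducible subquotient of $V$ is a power of the cyclotomic character.
\end{thm}

\begin{prop}\label{abelian}
Let $V$ be a semisimple representation of $G_\qq$ that is pure and of level one. Suppose that, for some number field $F$, the restriction of $V$ to $G_F$ is a sum of subquotients of the cohomology of a product of smooth projective curves $C_j$ over $F$. Then all Hodge--Tate weights of $V$ are equal.
\end{prop}

\begin{proof}
Let $\mathbf{G}\subset\GL(V)$ be the Zariski closure of the image of $G_\qq$. It is reductive. Let $\mathfrak g\subset\End(V)$ be its Lie algebra. Then $\mathfrak g$ is a semisimple representation of $G_\qq$, of level one and pure of weight zero.

Set $H=\qq_7(-1)\oplus\bigoplus_jH^1(C_j)$. The restriction of $V$ to $G_F$ lies in the tensor category generated by $H$. Hence the Zariski closure of $G_F$ in $\GL(H)$ surjects onto a subgroup of finite index in $\mathbf G$. It follows that $\mathfrak g$ is a subquotient of $\End(H)$ as a representation of $G_F$. The Hodge--Tate weights of $H$ are $0$ and $1$, so those of $\mathfrak g$ lie in $\{-1,0,1\}$.

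By Theorem~\ref{fontaine} and purity, $G_\qq$ acts trivially on $\mathfrak g$. Therefore the identity component $\mathbf G^\circ$ is commutative. A faithful representation of $\mathbf G/\mathbf G^\circ$ lies in the tensor category generated by $V$, so it has level one. A crystalline representation with finite image is unramified. By Minkowski's theorem, $\mathbf G=\mathbf G^\circ$.

Thus $G_\qq$ acts on $V$ through an abelian quotient that is unramified away from $7$. By the Kronecker--Weber theorem, it acts through the cyclotomic character $G_\qq\to\zz_7^\times$. Over $\overline{\qq}_7$, the representation $V$ is therefore a sum of characters of $\zz_7^\times$. Each of them is Hodge--Tate, so it agrees with an integral power of the cyclotomic character on an open subgroup. Purity forces all of the exponents to be equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
Let $X$ be the coarse space of $\X_\qq$, and let $\widetilde X\to X$ be a projective resolution over $\qq$. The representation $H^i(X)=H^i(\X_\qq)$ is pure of weight $i$. It is unramified away from $7$ by \cite{BE}, and crystalline at $7$ by the comparison theorem for smooth proper stacks \cite{KP}.

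Suppose that $X_\cc$ is dominated by a product of curves. By spreading out and specializing, there is a dominant rational map $P\dashrightarrow X_F$ from a product of smooth projective curves over a number field $F$. After fixing general points in some of the factors and enlarging $F$, we may assume that the map is generically finite. Choose a smooth dense open set $U\subset X$, defined over $\qq$, over which $\widetilde X\to X$ is an isomorphism. Shrink it so that some dense open set $P^\circ\subset P$ is finite and \'etale over $U_F$.

Let $T=W_iH^i(U)$. This is the image of $H^i(\widetilde X)$. It is also the image of $H^i(X)$, because $X$ is a proper rational homology manifold. In particular, $T$ has level one. Pullback embeds $T$ in $W_iH^i(P^\circ)$, which is a quotient of $H^i(P)$. Proposition~\ref{abelian}, applied to the semisimplification of $T$, shows that all Hodge--Tate weights of $T$ are equal.

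Now suppose that $\X_\cc$ has a nonzero holomorphic $i$-form, with $i>0$. Forms on the smooth locus of a variety with quotient singularities extend to any resolution \cite{Freitag}, so $h^{i,0}(\widetilde X)\neq0$. Hence both $0$ and $i$ are Hodge--Tate weights of $H^i(\widetilde X)$. The kernel of $H^i(\widetilde X)\to T$ is spanned by the images of the Gysin maps from resolutions of the components of $\widetilde X\smallsetminus U$ \cite[Corollaire~8.2.8]{HodgeIII}. Its Hodge--Tate weights therefore lie between $1$ and $i-1$. Thus both $0$ and $i$ are Hodge--Tate weights of $T$, which is a contradiction.
\end{proof}

\section{Application to pointed curves}\label{pointed}

To apply Theorem~\ref{arith}, we need holomorphic forms on $\Mb_{g,n}$. In genus $1$ and $2$, the forms below are well known; see \cite{FP}. In genus $3$ and $4$, they were predicted by Faber and Farkas, respectively, as reported in \cite[Section~1.2]{PS}. We include the short constructions.

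\begin{lem}\label{forms}
For every $g\geq1$, there is an integer $n(g)$ such that the complex stack $\Mb_{g,n(g)}$ has a nonzero canonical form. One can take $n(1)=11$, $n(2)=14$, $n(3)=15$ and $n(4)=16$.
\end{lem}

\begin{proof}
For $g=1$, the cusp form of weight $12$ gives a canonical form on $\Mb_{1,11}$ \cite{FP}. Let $g\geq2$. The forgetful map $\Mb_{g,n}\to\Mb_g$ is a composition of $n$ families of nodal curves, and the Hodge bundle of each is pulled back from $\ee$. Hence
\[
H^0(\Mb_{g,n},K_{\Mb_{g,n}})=H^0(\Mb_g,K_{\Mb_g}\otimes\ee^{\otimes n}).
\]
The line bundle $\lambda$ is a direct summand of $\ee^{\otimes g}$. Since $\lambda$ is big, $K_{\Mb_g}+j\lambda$ has a nonzero section for some $j\geq 0$, and we may take $n(g)=gj$.

For $g=2$, the relation $10\lambda=\delta_0+2\delta_1$ and \eqref{mumford} give $K_{\Mb_2}+7\lambda=2\delta_1$. For $g=3$, the hyperelliptic divisor has class $H=9\lambda-\delta_0-3\delta_1$, so $K_{\Mb_3}+5\lambda=2H+4\delta_1$.

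For $g=4$, the multiplication map $\Sym^2\ee\to\Q$ is a generically surjective map between bundles of ranks $10$ and $9$. Since $\det\Sym^2\ee=5\lambda$, its ninth exterior power is a nonzero section of $\Sym^2\ee\otimes\OO(8\lambda-\delta)$. The tensor square of this section is a nonzero section of
\[
\ee^{\otimes4}\otimes\OO(16\lambda-2\delta)=K_{\Mb_4}\otimes\ee^{\otimes4}\otimes\OO(3\lambda)\subset K_{\Mb_4}\otimes\ee^{\otimes16}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $g\geq31$. A dominant rational map from a product of curves to $M_g$ depends nontrivially on at least one factor. Take that factor for $W$ and the product of the others for $Y$. Theorem~\ref{slices} then gives $1>(g-1)/30$, which is false. Hence $M_g$ is not dominated by a product of curves. Since $M_{g,n}$ dominates $M_g$, neither is any $M_{g,n}$.

Now let $1\leq g\leq30$. The stack $\Mb_{g,n(g)}$ is smooth and proper over $\zz$. By Theorem~\ref{arith} and Lemma~\ref{forms}, the space $M_{g,n(g)}$ is not dominated by a product of curves. The same then holds for $M_{g,n}$ whenever $n\geq n(g)$. Only finitely many pairs $(g,n)$ with $g\geq1$ remain.
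\end{proof}

\begin{proof}[Proof of Corollary~\ref{low}]
The negative assertions follow as above, from the values of $n(g)$ in Lemma~\ref{forms}. The spaces $M_{1,10}$, $M_{2,12}$, $M_{3,14}$ and $M_{4,15}$ are rational \cite{Belorousski,CF}. They are therefore dominated by products of projective lines, and so are the spaces with fewer marked points.
\end{proof}

\end{document}
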